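\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\crs}{cr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}

\swapnumbers
\numberwithin{equation}{section}
\makeatletter
  \let\c@equation\c@subsection
\makeatother
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\title[Testing conditions for Green operators]{Testing conditions for Green operators and Hardy inequalities: which geometry is necessary}
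\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the graphs on which Sawyer-type testing characterizes weighted norm inequalities for Green operators with arbitrary coefficients. No doubling, Harnack or quasi-metric property is assumed. The two-weight $L^p$ inequality is uniformly equivalent to testing on the Green function if and only if the treewidth is bounded; in particular, testing fails on planar graphs. The weighted $L^2$ Hardy inequality is uniformly equivalent to the Kerman--Sawyer condition on level sets of the Green function if and only if some minor is excluded; in particular, this condition is necessary and sufficient on every planar graph. The proofs replace stopping cubes by a random walk built from extremal functions.
\end{abstract}

\maketitle

\section{Introduction}
E. T. Sawyer \cite{S88} showed that a Riesz potential is bounded between two weighted Lebesgue spaces as soon as the operator and its adjoint are bounded on indicators of cubes. Much of the later work on this theorem has aimed at removing geometric hypotheses from it. This led from $\R^n$ to spaces of homogeneous type \cite{SW92,SWZ96,VW98}, and then, in the work of A. Kairema \cite{K}, to geometrically doubling spaces with arbitrary measures.

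In all these results the kernel is essentially constant when one variable moves on the scale of the distance between the two, and the proofs pass to model operators that live on a tree of cubes. The potentials that occur in practice are Green potentials, and a Green function has no such regularity once the coefficients of the equation are allowed to degenerate. One may therefore ask whether the tree is only a device of the proof, or whether testing really needs it.

We answer this question for Green operators on graphs. With two independent measures, a tree structure is both sufficient and necessary. For the Hardy inequality, which is one of the main applications of the theory, much less is needed, and the exact requirement is met by every planar graph.

\subsection{Set-up: spaces and operators}
Let $\Gamma$ be a countable, locally finite, simple graph with vertex set $X$. All measures on $X$ are positive and finite on points.

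\begin{definition}[Network]
A \emph{network} on $\Gamma$ consists of functions $d\colon X\to(0,\infty)$ and $c\colon X\times X\to[0,\infty)$, with $c(x,y)=0$ unless $x$ and $y$ are adjacent, for which the \emph{Green function}
\[
K(x,y):=\sum_{\gamma\colon x\to y}\wt(\gamma),\qquad
\wt(\gamma_0,\dots,\gamma_n):=\frac{c(\gamma_0,\gamma_1)\cdots c(\gamma_{n-1},\gamma_n)}{d(\gamma_0)\cdots d(\gamma_n)},
\]
is finite. The sum is over all finite walks from $x$ to $y$. The network is \emph{electrical} if $c$ is symmetric and $\kappa(x):=d(x)-\sum_y c(x,y)\ge0$.
\end{definition}

Thus $K$ is the minimal fundamental solution of $Lu(x)=d(x)u(x)-\sum_yc(x,y)u(y)$. Arbitrary drifts, potentials and Dirichlet conditions are included. For $1<p\le q<\infty$ and measures $\sigma,\omega$ we study the norm $\|T\|_{L^p_\sigma\to L^q_\omega}$ of the \emph{Green operator}
\[
T(f\,d\sigma)(x)=\int K(x,y)f(y)\,d\sigma(y),\qquad\text{with adjoint}\quad T^*(g\,d\omega)(y)=\int K(x,y)g(x)\,d\omega(x).
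\]
There are no cubes in this generality, and we test on the Green function itself. Call a vertex \emph{relevant} if it lies on a walk of positive weight from $\supp\omega$ to $\supp\sigma$.

\begin{definition}[Testing conditions]
With suprema over the relevant vertices $v$, let
\[
[\sigma,\omega]:=\sup_v\frac{\|T(K(v,\cdot)^{p'-1}\,d\sigma)\|_{L^q_\omega}}{\|K(v,\cdot)^{p'-1}\|_{L^p_\sigma}},\qquad
[\omega,\sigma]^*:=\sup_v\frac{\|T^*(K(\cdot,v)^{q-1}\,d\omega)\|_{L^{p'}_\sigma}}{\|K(\cdot,v)^{q-1}\|_{L^{q'}_\omega}}.
\]
A quotient with infinite denominator is interpreted as $\infty$.
\end{definition}

The walks from $x$ to $y$ that visit $v$ have total weight
\begin{equation}\label{eq:through}
K(x,v)K(v,y)/K(v,v)\le K(x,y).
\end{equation}
Hence the denominators are finite when $T$ is bounded, and both testing constants are at most $\|T\|_{L^p_\sigma\to L^q_\omega}$.

For an electrical network and a measure $\mu$, let $\Lambda(\mu)\in[0,\infty]$ be the best constant in the \emph{Hardy inequality} for finitely supported $u$,
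\begin{equation}\label{eq:hardy}
\int u^2\,d\mu\le\Lambda(\mu)\,\En(u),\qquad \En(u):=\frac12\sum_{x,y}c(x,y)(u(x)-u(y))^2+\sum_x\kappa(x)u(x)^2 .
\end{equation}
A \emph{Green ball} is a set $B=\{y\colon K(v,y)>s\}$ with $v\in X$ and $s>0$. We put
\begin{equation}\label{eq:KS}
[\mu]:=\sup_B\frac1{\mu(B)}\int_B\int_BK(x,y)\,d\mu(x)\,d\mu(y),
\end{equation}
where $B$ runs over the Green balls of positive measure, and $[\mu]:=\infty$ if one of them has infinite measure.

\subsection{Earlier results}
Besides the papers mentioned above, the two-weight theorem for positive dyadic operators has been proved in \cite{LSU,Treil,H12} by level set and stopping time arguments. Kalton and Verbitsky \cite{KV} obtained testing theorems for kernels whose reciprocal is a quasi-metric. A general Green function belongs to neither class.

On the half-line, \eqref{eq:hardy} is characterized by Muckenhoupt's condition \cite{Mu}, and there are testing conditions on trees \cite{EHP,ARS}. Maz'ya's capacitary criterion \cite{Ma} holds on all graphs; see Miller, Walkington and Wang \cite{MWW} and Das, Keller and Pinchover \cite{DKP}. It has to be checked on all finite sets. For the Laplacian in $\R^n$, $n\ge3$, Kerman and Sawyer \cite{KS} replaced it by the condition \eqref{eq:KS}, in which the Green balls are then Euclidean balls. This reduction relies on the regularity of the Newtonian kernel.

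\subsection{Aims of the present paper}
We prove two theorems, each with a converse. Treewidth and minors are recalled in Section~\ref{sec:graphs}.

\begin{theorem}\label{thm:A}
\begin{enumerate}
\item[(i)] Let $1<p\le q<\infty$, and let $\Gamma$ have treewidth at most $k$. Then for every network on $\Gamma$ and all measures $\sigma,\omega$,
\[
\|T\|_{L^p_\sigma\to L^q_\omega}\le(4k+4)^{\max(p',q)}\big([\sigma,\omega]+[\omega,\sigma]^*\big).
\]
\item[(ii)] Let $1<p=q<\infty$ and $M<\infty$. There is a finite planar graph $\Gamma_0$ such that every graph with a $\Gamma_0$ minor carries an electrical network and finitely supported measures with
\[
\|T\|_{L^p_\sigma\to L^p_\omega}>M\big([\sigma,\omega]+[\omega,\sigma]^*\big).
\]
\end{enumerate}
Consequently, for each $p=q\in(1,\infty)$, the equivalence $\|T\|\approx[\sigma,\omega]+[\omega,\sigma]^*$ holds uniformly over all networks and measures on a class of finite graphs if and only if the class has bounded treewidth.
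\end{theorem}

\begin{theorem}\label{thm:B}
\begin{enumerate}
\item[(i)] Suppose that the complete graph on $t$ vertices is not a minor of $\Gamma$. Then for every electrical network on $\Gamma$ and every measure $\mu$,
\[
[\mu]\le\Lambda(\mu)\le C_t\,[\mu],
\]
where $C_t$ depends only on $t$.
\item[(ii)] For every $M<\infty$ there is a finite graph $\Gamma_0$ such that every graph with a $\Gamma_0$ minor carries an electrical network and a finitely supported measure with $\Lambda(\mu)>M[\mu]$.
\end{enumerate}
Consequently, $\Lambda(\mu)\approx[\mu]$ holds uniformly on a class of graphs if and only if the class excludes a minor.
\end{theorem}

For example, on $\Z^n$ with arbitrary coefficients, the two-weight testing theorem holds only for $n=1$, while the Kerman--Sawyer theorem holds exactly for $n\le2$. On a planar graph with $N$ vertices, Theorem~\ref{thm:B} replaces the $2^N$ sets of the capacitary criterion by at most $N^2$ sets, which do not depend on $\mu$. Since the constants are independent of the graph, the result passes to the continuum.

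\begin{corollary}\label{cor:torus}
Let $a,\kappa,m$ be smooth positive functions on the two-dimensional torus, let $d\mu=m\,dx$, and let $K$ be the Green function of $-\operatorname{div}(a\nabla)+\kappa$. The best constant in
\[
\int u^2m\,dx\le\Lambda\int\big(a|\nabla u|^2+\kappa u^2\big)\,dx
\]
satisfies $[\mu]\le\Lambda\le C[\mu]$, with $[\mu]$ as in \eqref{eq:KS} and an absolute constant $C$.
\end{corollary}

No $A_2$, doubling or Poincar\'e constant of the weight $a$ enters here. We note two limits of these results. The Hardy inequality is treated only for the quadratic energy. The converse statements concern the testing conditions defined above, and do not exclude criteria of a different form.

The method is as follows. An extremal pair for the norm inequality turns the weights $\wt(\gamma)$ into a probability measure on walks. If the testing constants are much smaller than the norm, then walks started from two points with a common predecessor almost never meet. A pigeonhole argument rules this out for bounded treewidth (Section~\ref{sec:tw}). A spanning forest and a crossing inequality rule it out for reversible walks when a minor is excluded (Section~\ref{sec:meet}). The latter step may be compared with the work of Benjamini, Curien and Georgakopoulos \cite{BCG} on intersections of walks in infinite planar graphs. Crossing inequalities were used for eigenvalue bounds by Biswal, Lee and Rao \cite{BLR}.

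\section{Definitions, notations and graph lemmas}\label{sec:graphs}

\subsection{Treewidth and minors}\label{sub:tw}
The graph $\Gamma$ has \emph{treewidth at most $k$} if there are a countable rooted tree $\mathscr D$ and sets $X_Q\subseteq X$, $Q\in\mathscr D$, of at most $k+1$ points, with two properties. The ends of each edge lie in a common $X_Q$, and for each $x$ the nodes $Q$ with $x\in X_Q$ form a non-empty subtree. We write $Q\preceq Q'$ if $Q'=Q$ or $Q'$ is an ancestor of $Q$. For a walk $\gamma$, the nodes $Q$ for which $X_Q$ meets $\gamma$ also form a subtree, and $\tp(\gamma)$ denotes its highest node. So, if $x$ lies on $\gamma$, then $\tp(x)\preceq\tp(\gamma)$, and $\gamma$ meets $X_Q$ whenever $\tp(x)\preceq Q\preceq\tp(\gamma)$.

A finite graph $\Gamma_0$ is a \emph{minor} of $\Gamma$ if there are disjoint finite connected sets $A_u\subseteq X$, one for each vertex $u$ of $\Gamma_0$, such that $A_u$ and $A_v$ are joined by an edge whenever $u$ and $v$ are adjacent. We use two classical theorems.
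\begin{enumerate}
\item[(1)] (Robertson and Seymour \cite{RS}.) Each finite planar graph is a minor of every finite graph of sufficiently large treewidth.
\item[(2)] (Mader \cite{Mad}.) For each finite graph $H_0$ there is a number $\Delta$ such that every finite graph with $n$ vertices and more than $\Delta n$ edges contains a subdivision of $H_0$.
\end{enumerate}
By (1), the last sentence of Theorem~\ref{thm:A} follows from parts (i) and (ii).

\begin{lemma}[Contraction]\label{lem:contract}
Let $K$ be the Green function of an electrical network with $\kappa>0$ on a minor $\Gamma_0$ of $\Gamma$. There are electrical networks on $\Gamma$ whose Green functions $K_R$ satisfy $K_R(x,y)\to K(u,v)$ as $R\to\infty$, for $x\in A_u$ and $y\in A_v$. Moreover $K_R(x,y)=0$ if $x\ne y$ and $x\notin\bigcup_uA_u$.
\end{lemma}

\begin{proof}
Give the edges inside each $A_u$ the conductance $R$, one edge between $A_u$ and $A_v$ the conductance $c(u,v)$, and all other edges the conductance $0$. Spread $\kappa(u)$ evenly over $A_u$, and let $\kappa=1$ elsewhere. The function $K_R(\cdot,y)$ minimizes $\En_R(\phi)-2\phi(y)$. These minimizers are bounded. Each of their limit points is constant on every $A_u$ and is a minimizer among such functions, so it equals $K(\cdot,v)$.
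\end{proof}

The next lemma is the crossing inequality of \cite{ACNS,Lei} in a form suited to excluded minors; compare \cite{BLR} and the almost-embeddings of Korhonen and Lokshtanov \cite{KL}.

\begin{lemma}[Crossing inequality]\label{lem:cross}
Suppose that $\Gamma$ has no complete minor on $t$ vertices. Let $H$ be a finite simple graph with $n$ vertices and $e$ edges. Assign to each vertex $a$ of $H$ a point $\phi(a)\in X$, and to each edge $ab$ a finite connected set $\phi(ab)\subseteq X$ containing $\phi(a)$ and $\phi(b)$. Let $\crs$ be the number of pairs of edges that have four distinct ends and whose sets intersect. Then, with $\Delta$ depending only on $t$,
\[
e\le\Delta n/\tau+\tau^2\crs\qquad\text{for all }0<\tau\le1.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be Mader's constant for the complete graph on $t$ vertices with every edge subdivided twice. Suppose first that $\crs=0$ and $e>\Delta n$. Then $H$ has $t$ vertices that are pairwise joined by internally disjoint paths of at least three edges. For each of these vertices $a$, let $A_a$ be the union of the sets of the path edges at $a$. For each path, with ends $a$ and $b$, let $M_{ab}$ be the union of the sets of its remaining edges.

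All these sets are connected. As $\crs=0$, the $A_a$ are pairwise disjoint, the $M_{ab}$ are pairwise disjoint, and $M_{ab}$ meets $A_a$, $A_b$ and no other $A_{a'}$. Shortest paths from $A_a$ to $A_b$ inside $M_{ab}$ now give a complete minor on $t$ vertices, a contradiction.

In general, deleting one edge from each crossing pair gives $e\le\Delta n+\crs$. Apply this to the subgraph obtained by keeping each vertex independently with probability $\tau$, and take expectations. This gives $\tau^2e\le\Delta\tau n+\tau^4\crs$.
\end{proof}

\section{The random walk model of $T$}\label{sec:model}
Fix a finite set $U\subseteq X$. Let $K^U\le K$ be the sum of $\wt(\gamma)$ over the walks that meet $U$, and let $T^U$ be the operator with this kernel. Note that $K^U(x,y)=K(x,y)$ if $x$ or $y$ is in $U$. Let $f,g\ge0$ be such that
\[
F:=T^U(f\,d\sigma)\quad\text{and}\quad G:=(T^U)^*(g\,d\omega)
\]
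are finite and $N:=\int Fg\,d\omega\in(0,\infty)$. For a walk $\gamma$ from $x$ to $y$ that meets $U$, put
\[
\PP(\gamma):=N^{-1}g(x)\omega(x)\wt(\gamma)f(y)\sigma(y).
\]
This is a probability measure. Its initial point $x$ has the law $\alpha=N^{-1}gF\omega$, and its final point $y$ has the law $\beta=N^{-1}fG\sigma$.

For any $x$ with $F(x)>0$, let $\PP_x(\gamma):=\wt(\gamma)f(y)\sigma(y)/F(x)$, on the walks from $x$ that meet $U$. For $x\in\supp\alpha$ this is $\PP$ conditioned on its initial point. Symmetrically, define $\PP^*_y$ on the walks that end at $y$, read backwards. Weights multiply under concatenation, so a $\PP_x$-walk that arrives at a point $u\in U$ continues as a $\PP_u$-walk, and likewise for $\PP^*_y$.

Let $U_0:=\{v\in U\colon F(v)G(v)>0\}$ be the set of points of $U$ visited with positive probability. By \eqref{eq:through}, for $v\in U_0$,
\begin{equation}\label{eq:hit}
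h_v(x):=\PP_x(v\in\gamma)=\frac{K(x,v)F(v)}{K(v,v)F(x)},\qquad
h^*_v(y):=\PP^*_y(v\in\gamma)=\frac{K(v,y)G(v)}{K(v,v)G(y)}.
\end{equation}
Where $F(x)=0$ we have $K(x,v)=0$ and put $h_v(x)=0$; similarly for $h_v^*$. Clearly
\begin{equation}\label{eq:super}
h_v(x)\ge h_u(x)h_v(u),\qquad h^*_v(y)\ge h^*_u(y)h^*_v(u)\qquad(u,v\in U_0).
\end{equation}
We write $P\phi(x):=T^U(f\phi\,d\sigma)(x)/F(x)$ for the conditional expectation of $\phi(y)$ given $x$.

The following partition of unity takes the place of the principal cubes. It is a form of the theorem that entrywise powers of a potential matrix are potential matrices \cite{DMS}.

\begin{lemma}\label{lem:unity}
Let $r\ge1$ and $A\subseteq U_0$. There is $w\colon A\to[0,1]$ such that
\[
S(x):=\sum_{v\in A}w(v)h_v(x)^r\le1\quad\text{for all $x$, with equality for }x\in A.
\]
The same holds for the functions $h^*_v$.
\end{lemma}

\begin{proof}
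By Brouwer's theorem there is $w\in[0,1]^A$ with $w(u)=\big(1-\sum_{v\ne u}w(v)h_v(u)^r\big)_+$ for all $u\in A$. Since $h_u(u)=1$, we have $S\ge1$ on $A$ and $S=1$ on $A':=\supp w$. Let $p_u(x)$ be the $\PP_x$-probability that the walk first visits $A'$ at $u$. For $v\in A'$ we have $h_v(x)=\sum_{u\in A'}p_u(x)h_v(u)$. Jensen's inequality gives $S(x)\le\sum_{u\in A'}p_u(x)S(u)\le1$.
\end{proof}

\section{Strong type norm inequality on graphs of bounded treewidth}\label{sec:tw}

\subsection{Proof of Theorem~\ref{thm:A}(i)}
Assume that the testing constants are finite. We may delete the vertices that are not relevant, as this changes neither the norm nor the testing constants. Let $\mathscr D_0$ be a finite subtree of $\mathscr D$ containing the root, and let $U:=\bigcup_{Q\in\mathscr D_0}X_Q$. By monotone convergence it suffices to estimate $N:=\|T^U\|_{L^p_\sigma\to L^q_\omega}$, and we may assume $N>0$.

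Splitting each walk at its first visit to $U$ gives $K^U(x,y)=\sum_{v\in U}e_v(x)K(v,y)$, where $0\le e_v\le K(\cdot,v)/K(v,v)$. The test functions have finite norms, so $T^U$ is bounded and of finite rank. Hence its norm is attained: there are $f,g\ge0$ with $\|f\|_{L^p_\sigma}=\|g\|_{L^{q'}_\omega}=1$ and $\int Fg\,d\omega=N$. Equality in H\"older's inequality gives
\[
F=Ng^{q'-1}\quad\omega\text{-a.e.},\qquad G=Nf^{p-1}\quad\sigma\text{-a.e.}
\]
We use the model of Section~\ref{sec:model} for this pair. Its marginals are $\alpha=g^{q'}\omega$ and $\beta=f^p\sigma$.

\begin{lemma}[Consequence of testing]\label{lem:upper}
Let $\phi_v:=(h_v^*)^{p'-1}$. Then $\int\max_{u\in U_0}P\phi_u\,d\alpha\le[\sigma,\omega]/N$.
\end{lemma}

\begin{proof}
By \eqref{eq:hit} and $G=Nf^{p-1}$, the function $f\phi_v$ is $\sigma$-a.e.\ a constant multiple of the test function $K(v,\cdot)^{p'-1}$. Since $p\le q$ and $\alpha$ is a probability measure,
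\[
N\|P\phi_v\|_{L^p_\alpha}\le N\|P\phi_v\|_{L^q_\alpha}=\|T^U(f\phi_v\,d\sigma)\|_{L^q_\omega}\le[\sigma,\omega]\,\|\phi_v\|_{L^p_\beta}.
\]
Take $w$ from Lemma~\ref{lem:unity} for the functions $h_v^*$, with $r=p'$ and $A=U_0$. By \eqref{eq:super}, for each $u\in U_0$,
\[
\sum_vw(v)(P\phi_v)^p\ge(P\phi_u)^p\sum_vw(v)h^*_v(u)^{p'}=(P\phi_u)^p .
\]
Therefore
\[
\int\max_u(P\phi_u)^p\,d\alpha\le\Big(\frac{[\sigma,\omega]}N\Big)^p\int\sum_vw(v)(h_v^*)^{p'}\,d\beta\le\Big(\frac{[\sigma,\omega]}N\Big)^p ,
\]
and H\"older's inequality completes the proof.
\end{proof}

For $x\in\supp\alpha$, let $Q(x)$ be the highest node $Q\succeq\tp(x)$ with $\PP_x(\tp(\gamma)\succeq Q)\ge\frac14$. Define $Q^*(y)$ in the same way from $\PP^*_y$. Every walk under consideration has $\tp(\gamma)\in\mathscr D_0$, so these nodes belong to $\mathscr D_0$.

By maximality, each of the events $\tp(\gamma)\succ Q(x)$ and $\tp(\gamma)\succ Q^*(y)$ has $\PP$-probability at most $\frac14$. So with probability at least $\frac12$, both $Q(x)$ and $Q^*(y)$ are $\succeq\tp(\gamma)$, and then they are comparable. Thus one of the events
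\[
\tp(y)\preceq Q(x)\preceq Q^*(y),\qquad\qquad\tp(x)\preceq Q^*(y)\preceq Q(x)
\]
has probability at least $\frac14$.

Suppose it is the first. On this event a fresh $\PP^*_y$-walk meets $X_{Q(x)}$ with probability at least $\frac14$, by \ref{sub:tw}. Hence $h_u^*(y)\ge(4k+4)^{-1}$ for some $u\in X_{Q(x)}\cap U_0$. It follows that
\[
\int\max_uP\phi_u\,d\alpha\ge\frac1{k+1}\,\E\sum_{u\in X_{Q(x)}\cap U_0}\phi_u(y)\ge\frac1{k+1}\cdot\frac14\cdot(4k+4)^{1-p'}=(4k+4)^{-p'} .
\]
Lemma~\ref{lem:upper} gives $N\le(4k+4)^{p'}[\sigma,\omega]$. In the second case, the same argument for the adjoint, with the exponents $q'\le p'$, gives $N\le(4k+4)^q[\omega,\sigma]^*$.\qed

\begin{remark}
Consider a positive dyadic operator with kernel $\sum_Q\lambda_Q\chi_Q(x)\chi_Q(y)$ on a finite tree of cubes, and write $Q^{(1)}$ for the parent of $Q$. Take two vertices $Q^\uparrow,Q^\downarrow$ for each cube, $d=1$, and
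\[
c(Q^\uparrow,Q^{(1)\uparrow})=c(Q^{(1)\downarrow},Q^\downarrow)=1,\qquad c(Q^\uparrow,Q^\downarrow)=\lambda_Q .
\]
Place $\omega$ on the vertices $Q^\uparrow$ and $\sigma$ on the vertices $Q^\downarrow$ of the smallest cubes. The dyadic kernel is then the Green function of this network. The sets $X_Q=\{Q^\uparrow,Q^\downarrow,Q^{(1)\uparrow},Q^{(1)\downarrow}\}$ show that the treewidth is at most $3$.

A walk that ends in $Q$ and meets $X_Q$ passes through $Q^\downarrow$. So Lemma~\ref{lem:upper} is only needed at the vertices $Q^\downarrow$, where $K(Q^\downarrow,\cdot)=\chi_Q$, and its dual only at the vertices $Q^\uparrow$. We thus recover the dyadic Sawyer theorem, with testing on indicators of cubes, without any stopping time.
\end{remark}

\section{Failure of the two-weight testing theorem in the plane}\label{sec:counter}
We prove Theorem~\ref{thm:A}(ii). Fix $1<p<\infty$ and an integer $n\ge2$, and put $r:=p'$, $\varepsilon:=1/n$ and $\theta:=1/n^2$. The example is a planar hierarchy of $n$ levels. It is arranged so that the norm of every test function is carried by a part of the space on which the operator is small.

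\subsection{Modules}
A \emph{module} is a finite acyclic directed graph with the following data. The vertices without incoming edges are the \emph{inputs}, and they carry a strictly positive probability measure $\iota$. The vertices without outgoing edges are the \emph{terminals}, and each is labelled \emph{main} or \emph{side}. At every other vertex the outgoing edges carry positive transition probabilities $c$ with sum $1$. Finally, the graph is drawn in the plane with all inputs on the outer face.

With $d=1$, the Green function $K(v,y)$ is the probability that the walk from $v$ visits $y$. Let $m(v):=\int K(z,v)\,d\iota(z)>0$ be the flow through $v$, and put
\[
D(v):=\varepsilon\sum_{y\text{ side}}K(v,y)^rm(y)^{1-r}-\sum_{y\text{ main}}K(v,y)^rm(y)^{1-r}.
\]
We construct modules $\mathcal M_1,\dots,\mathcal M_n$ with two properties:
\begin{enumerate}
\item[(a)] $D(v)>0$ for every vertex $v$ that is not a main terminal;
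\item[(b)] from each input of $\mathcal M_j$, the walk ends at a side terminal with probability at most $j\theta$.
\end{enumerate}
The module $\mathcal M_1$ has $I$ inputs of equal mass. From each of them the walk goes to a private side terminal with probability $\theta$, and otherwise to one common main terminal. At an input, $D=\varepsilon\theta I^{r-1}-(1-\theta)$, which is positive for large $I$.

\subsection{The inductive step}
Let $z_1,\dots,z_J$ be the inputs of $\mathcal M_j$ in their order along the outer face, and let $b=b_j\ge2$ be large. A \emph{block} consists of a directed path $s_1\to\dots\to s_J$, a copy of $\mathcal M_j$, the edges $s_i\to z_i$, and one outgoing edge at $s_J$. From $s_i$ the walk moves to $z_i$ with probability $\iota(z_i)b^{-i}$, and otherwise along the other edge. In particular,
\begin{equation}\label{eq:rare}
\text{from outside, the walk enters a given copy of $\mathcal M_j$ with probability at most }1/b_j .
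\end{equation}
Arrange blocks in a complete $J$-ary tree of large depth $h$, where the outgoing edge of the $i$th child of a block leads to the vertex $s_i$ of that block. In the last generation, each $s_i$ instead receives an edge from a new input. The outgoing edge of the root block leads to a new side terminal. This is the graph of $\mathcal M_{j+1}$.

The new vertices form a tree. Draw it so that the children join each path $s_1\dots s_J$ from the right, and draw the copy of $\mathcal M_j$ in a thin strip along the left side of that path. The drawing is planar, and the new inputs lie on the outer face.

We choose the input measure so that in each block the flow through $s_i$ is $\rho b^i$, for some $\rho>0$ depending on the block. This requires the lateral inflow $\rho b$ at $s_1$ and $\rho(b^i-b^{i-1}+\iota(z_{i-1}))$ at $s_i$ for $i\ge2$, and it produces the outflow $\rho(b^J-\iota(z_J))$. All these numbers are positive. So the $\rho$'s and the input masses are determined successively from the root block, and we normalize the total mass to $1$. The flow into $z_i$ is $\rho\,\iota(z_i)$. Thus on each copy of $\mathcal M_j$ the new flow is $\rho$ times the old one.

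To check (a), note that at a vertex inside a copy, $D$ has only been multiplied by $\rho^{1-r}$. Let $v$ be a new vertex, and consider a copy that can be reached from $v$. Since the new vertices form a tree, the walk from $v$ can join the path of that block at only one vertex $s_i$. On the terminals of the copy we therefore have
\[
K(v,\cdot)=\text{const}\cdot\big(K(z_i,\cdot)+O(1/b)\big),
\]
with a positive constant, and with an error bound that depends only on $\mathcal M_j$. As $D(z_i)>0$ in $\mathcal M_j$, this copy makes a positive contribution to $D(v)$ when $b$ is large, whatever $h$ is. The new side terminal also contributes a positive amount. This proves (a).

Let $k_j$ be the least positive value of $K$ in $\mathcal M_j$. We take $b_j$ so large that, in addition,
\begin{equation}\label{eq:bj}
b_j^{1-p}\le\varepsilon\,k_j^{p-1}/n .
\end{equation}
From a new input, the new side terminal is reached with probability at most $(1-\iota(z_J)b^{-J})^h$. This is at most $\theta$ for large $h$, which gives (b).

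\subsection{The measures}
We now work in $\mathcal M_n$. Let $I_j$ be the set of inputs of all copies of $\mathcal M_j$. A vertex has \emph{level} $j$ if it lies in a copy of $\mathcal M_j$ but in no copy of $\mathcal M_{j-1}$. Let $\beta$ be the restriction of $m$ to the terminals, which is a probability measure, and put
\[
\sigma:=m^{1-r}\ \text{ on the terminals},\qquad\omega:=m/n\ \text{ on }I_1\cup\dots\cup I_n .
\]
Every vertex is relevant. The isometry $f\mapsto\phi=f\sigma$ from $L^p_\sigma$ to $L^p_\beta$ turns $T$ into
\[
P\phi(x)=\sum_{y\text{ terminal}}K(x,y)\phi(y),\qquad P\colon L^p_\beta\to L^p_\omega ,
\]
and turns the test function at $v$ into $\phi_v=(K(v,\cdot)/m)^{r-1}$.

A walk visits each $I_j$ at most once, so $\sum_{x\in I_j}m(x)K(x,v)\le m(v)$, with equality if $v$ has level $j$. By H\"older's inequality and (b),
\begin{equation}\label{eq:small}
\|P\|\le1,\qquad\|\chi_{I_j}P\|\le n^{-1/p},\qquad\|P\chi_{\rm side}\|\le\varepsilon^{1/p'} .
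\end{equation}
A walk from $I_n$ to a main terminal visits every $I_j$. So $\omega$ has total mass at least $1-\varepsilon$, and $P1=1$ gives $\|P\|\ge\frac12$.

\begin{lemma}\label{lem:tests}
Both testing constants are at most $2(n^{-1/p}+n^{-1/p'})$.
\end{lemma}

\begin{proof}
If $v$ is not a main terminal, (a) gives $\|\chi_{\rm main}\phi_v\|_{L^p_\beta}^p\le\varepsilon\|\phi_v\|_{L^p_\beta}^p$. By \eqref{eq:small} the quotient at $v$ is then at most $\varepsilon^{1/p}+\varepsilon^{1/p'}$. If $v$ is a main terminal, then $\phi_v$ is a multiple of $\chi_{\{v\}}$. By \eqref{eq:rare} and \eqref{eq:bj},
\[
\|P\chi_{\{v\}}\|^p_{L^p_\omega}=\sum_x\omega(x)K(x,v)^p\le\big(1/n+b_1^{1-p}\big)m(v)\le\frac2n\,\beta(v).
\]
For the dual condition, let $v$ have level $j$ and let $g:=K(\cdot,v)^{p-1}$. This function vanishes on $I_i$ for $i<j$. If $j<n$, then \eqref{eq:rare} and \eqref{eq:bj} give
\[
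\sum_{i>j}\int_{I_i}g^{p'}d\omega\le b_j^{1-p}m(v)\le\varepsilon\,k_j^{p-1}\frac{m(v)}n\le\varepsilon\int_{I_j}g^{p'}d\omega .
\]
For $j=n$ the left side is zero. By \eqref{eq:small} the dual quotient is at most $n^{-1/p}+\varepsilon^{1/p'}$.
\end{proof}

\subsection{Passage to electrical networks}
Choose an integer function $\ell$ that increases strictly along the edges of $\mathcal M_n$. For $\delta>0$ and each edge $u\to v$, put $c_\delta(u,v)=c_\delta(v,u):=\delta^{\ell(v)-\ell(u)}c(u,v)$, and keep $d=1$. For small $\delta$ this is an electrical network with $\kappa>0$. Call its Green function $K_\delta$.

The kernel $\delta^{\ell(x)-\ell(y)}K_\delta(x,y)$ is the Green function for the weights $c(u,v)$ in the forward direction and $\delta^{2(\ell(v)-\ell(u))}c(u,v)$ in the backward direction. It therefore tends to $K$ as $\delta\to0$. Now, for any positive functions $a_1,a_2$, the triples
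\[
\big(a_1(x)K_\delta(x,y)a_2(y),\ \sigma,\ \omega\big)\qquad\text{and}\qquad\big(K_\delta,\ a_2^{p'}\sigma,\ a_1^{p}\omega\big)
\]
have the same norm and the same testing constants. These quantities depend continuously on the kernel, because no test function vanishes in the limit.

Taking $n$ large and then $\delta$ small, we obtain from Lemma~\ref{lem:tests} an electrical network on a planar graph $\Gamma_0$ that satisfies the inequality of Theorem~\ref{thm:A}(ii). If $\Gamma_0$ is a minor of $\Gamma$, apply Lemma~\ref{lem:contract} and put the masses of $u$ on one point of $A_u$. The norm and the testing constants converge as $R\to\infty$, and the proof is complete.\qed

\section{Intersections of reversible walks}\label{sec:meet}
Consider an electrical network, a measure $\mu$, and a finitely supported $f\ge0$ with $\int f\,d\mu>0$. We use the model of Section~\ref{sec:model} with $\sigma=\omega=\mu$, $g=f$ and $U\supseteq\supp f$. All walks then meet $U$, so $\PP$ and $\PP_x$ do not depend on $U$. The $\PP_x$ are the laws of a Markov chain that dies almost surely after finitely many steps. The measure $\PP$ is invariant under reversal, and both ends of the walk have the same finitely supported law $\pi$.

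Choose $x$ according to $\pi$, and let $y,y'$ be the final points of two independent $\PP_x$-walks. Start two further independent walks from $y$ and $y'$, and let $\Theta$ be the probability that these two have a common vertex.

\begin{proposition}\label{prop:meet}
If $\Gamma$ has no complete minor on $t$ vertices, then $\Theta\ge c_t$, where $c_t>0$ depends only on $t$.
\end{proposition}

\subsection{The random forest}
Write $\hat\gamma$ for the chronological loop erasure of $\gamma$. List the points of $\supp\pi$ in some order. From each point in turn, run the chain until it dies or hits one of the paths constructed earlier, and add the loop erasure of this walk. The result is a finite random forest $\mathcal F$, in which each tree is rooted at a point where a walk died. By Wilson's theorem \cite{W} (see also \cite[Section 4.1]{LP}), the law of $\mathcal F$ does not depend on the order.

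For $y\in\supp\pi$, let $\eta_y$ be the path in $\mathcal F$ from $y$ to its root, and let $W(y)$ be the $\pi$-measure of the tree of $y$. Listing $y$ first shows that $\eta_y$ has the law of $\hat\gamma$ under $\PP_y$. Listing $y$ and $y'$ first shows that the two points in the definition of $\Theta$ lie in the same tree of an independent $\mathcal F$ with probability at most $\Theta$. For $A\subseteq X$ put
\[
\nu(A):=\PP(\gamma\text{ meets }A).
\]
The next lemma says that the tree of $y$ is rarely much lighter than $\nu(\eta_y)$. It depends on reversibility.

\begin{lemma}\label{lem:heavy}
For $y\in\supp\pi$ and $s,\theta>0$, the event that $\nu(\eta_y)\ge s$ and $W(y)\le\theta s$ has probability at most $6\sqrt\theta$.
\end{lemma}

\begin{proof}
Let $z_1,z_2,\dots$ be independent with law $\pi$, and independent of $\mathcal F$. Let $A_n$ be the event that $\nu(\eta_y)\ge s$ and none of $z_1,\dots,z_n$ lies in the tree of $y$. Let $a_n$ be its probability.

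Construct $\mathcal F$ in the order $z_1,\dots,z_n,y,z_{n+1},\dots$, and put $S:=\eta_{z_1}\cup\dots\cup\eta_{z_n}$. On $A_n$ the walk from $y$ avoids $S$. Let $e(v):=\PP_v(\gamma\text{ avoids }S)$ and $\delta>0$. By the Markov property, the probability that the walk from $y$ avoids $S$ and visits a point with $e<\delta$ is at most $\delta$. So, with probability at least $a_n-\delta$, the event $A_n$ holds and $e\ge\delta$ on $\eta_y$.

In that case the walk from $z_{n+1}$, whose law is $\PP$, joins the tree of $y$ exactly when it meets $\eta_y$ before $S$. By reversal, this is as likely as meeting $\eta_y$ and avoiding $S$ after the last visit to $\eta_y$. That is at least as likely as meeting $\eta_y$ and avoiding $S$ after the first visit, which has probability at least $\delta\nu(\eta_y)\ge\delta s$. Hence
\[
a_n-a_{n+1}\ge\delta s\,(a_n-\delta).
\]
The $a_n$ decrease, so summation gives $1\ge(n+1)\delta s(a_n-\delta)$. Choosing $\delta=((n+1)s)^{-1/2}$, we get $a_n\le2((n+1)s)^{-1/2}$.

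Now let $n:=\lfloor1/(2\theta s)\rfloor$, so that $a_n\le2\sqrt{2\theta}$. On the event in the lemma, $A_n$ has conditional probability $(1-W(y))^n\ge\frac12$ given $\mathcal F$. So that event has probability at most $4\sqrt{2\theta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:meet}]
For $x\in\supp\pi$, let $s(x)$ be the least integer power of $2$ such that $\nu(\eta_x)>s(x)$ has probability at most $\frac14$. It exists because $\pi(x)\le\nu(\eta_x)\le1$. Then $\nu(\eta_x)>s(x)/2$ has probability at least $\frac14$. Lemma~\ref{lem:heavy} with $\theta=2^{-12}$ shows that
\begin{equation}\label{eq:eighth}
W(x)\ge2^{-13}s(x)\quad\text{with probability at least }\tfrac18 .
\end{equation}
Call a walk $\gamma$ from $x$ to $y$ \emph{good} if
\[
\nu(\hat\gamma)\le s(x)\qquad\text{and}\qquad W(y)\ge2^{-13}s(x).
\]
Let $\gamma$ have the law $\PP$, independently of $\mathcal F$. By reversibility, $s(x)\le s(y)$ with probability at least $\frac12$, while $\nu(\hat\gamma)>s(x)$ with probability at most $\frac14$. Together with \eqref{eq:eighth} at $y$, this shows that $\gamma$ is good with probability at least $\frac1{32}$.

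Fix a large integer $D$. For each value $s$ of the function $s(\cdot)$ we define a random bipartite graph $H_s$. Let $Y_s:=\{x\colon s(x)=s\}$, and take a Poisson process of \emph{centres} with intensity $s^{-1}\pi|_{Y_s}$. Several centres may sit at the same point. From each centre run $D$ independent walks, called its \emph{legs}. All of this is independent of $\mathcal F$.

The vertices of $H_s$ are the centres and the trees of $\mathcal F$ of $\pi$-measure at least $2^{-13}s$. Suppose that a leg $\gamma$ is good, that it ends at $y$, and that no other leg of the same centre ends in the tree of $y$. Then we join the centre to that tree by an edge, and assign to this edge the connected set $\hat\gamma\cup\eta_y$. To a centre we assign its position, and to a tree its root. Let $n_s,e_s,\crs_s$ be the numbers in Lemma~\ref{lem:cross} for this graph.

\emph{Vertices.} There are $\pi(Y_s)/s$ centres on average. A tree of measure $W$ occurs only for the powers of two $s\le2^{13}W$, whose sum is at most $2^{14}W$. The measures of the trees add up to $1$. Hence
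\[
\sum_ss\,\E n_s\le1+2^{14}\le2^{15}.
\]

\emph{Edges.} By the estimate for good walks and the bound $\Theta$ for two legs ending in the same tree,
\[
\sum_ss\,\E e_s\ge D\Big(\frac1{32}-D\Theta\Big).
\]

\emph{Crossings.} Distinct trees are disjoint. So each crossing involves legs $\gamma,\gamma'$ of distinct centres such that $\nu(\hat\gamma)\le s$ and $\hat\gamma$ meets $\hat\gamma'\cup\eta_{y'}$, where $y'$ is the final point of $\gamma'$. We count all such ordered pairs of legs, dropping every other condition. Fix $\gamma$. The legs of the other centres have intensity at most $Ds^{-1}\PP$. If $\gamma'$ has the law $\PP$, then each of $\hat\gamma'$ and $\eta_{y'}$ is distributed as the loop erasure of a $\PP$-walk, independently of $\gamma$. So each meets $\hat\gamma$ with probability at most $\nu(\hat\gamma)\le s$. Thus $\gamma$ has at most $2D$ partners on average, and
\[
\sum_ss\,\E\crs_s\le2D^2 .
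\]

Apply Lemma~\ref{lem:cross} with $\tau=D^{-2/3}$ to each $H_s$, multiply by $s$, take expectations and sum:
\[
\frac D{32}-D^2\Theta\le(2^{15}\Delta+2)D^{2/3}.
\]
Choose $D$, depending only on $t$, so that the right side is at most $D/64$. Then $\Theta\ge1/(64D)$.
\end{proof}

We next convert intersections into an estimate for hitting probabilities. The use of a two-parameter maximal inequality for this purpose is in the spirit of Fitzsimmons and Salisbury \cite{FS}.

\begin{lemma}\label{lem:cairoli}
Let $w$ be given by Lemma~\ref{lem:unity} with $r=2$ and $A=U_0$. Independent walks $\gamma,\gamma'$ from two points $y,y'$ of $\supp\pi$ have a common vertex in $U$ with probability at most
\[
54\Big(\sum_vw(v)h_v(y)h_v(y')\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Z:=\sum_{v\in\gamma\cap\gamma'\cap U_0}w(v)$, so that $\E Z=\sum_vw(v)h_v(y)h_v(y')$. We have
\[
\PP_y(u,v\in\gamma)\le h_u(y)h_v(u)+h_v(y)h_u(v).
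\]
Using Lemma~\ref{lem:unity} twice, we get $\sum_{u,v}w(u)w(v)\PP_y(u,v\in\gamma)^2\le4$. The same holds for $y'$, so $\E Z^2\le4$ by the Cauchy--Schwarz inequality.

Let $Z_{ij}$ be the conditional expectation of $Z$ given the first $i$ steps of $\gamma$ and the first $j$ steps of $\gamma'$. If $\gamma_i=\gamma'_j=u\in U_0$, then $Z_{ij}\ge\sum_vw(v)h_v(u)^2=1$. The walks are independent, so Doob's inequality can be applied in each index (Cairoli's inequality). It gives $\|\sup_{i,j}Z_{ij}\|_{3/2}\le9\|Z\|_{3/2}$. The probability in question is therefore at most
\[
27\,\E Z^{3/2}\le27(\E Z)^{1/2}(\E Z^2)^{1/2}\le54(\E Z)^{1/2}.\qedhere
\]
\end{proof}

\section{A characterization of the Hardy inequality}\label{sec:hardy}
In this section the network is electrical. We abbreviate $Tf:=T(f\,d\mu)$, $k_v:=K(v,\cdot)$ and $\Lambda:=\Lambda(\mu)$. Norms and inner products are those of $L^2_\mu$ unless otherwise indicated.

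\subsection{Preparations}\label{sub:prep}
Let finite sets $X_n$ increase to $X$, and let $K^{(n)}$ be the sum over the walks in $X_n$. It is the inverse of the positive definite matrix of $\En$ on $X_n$, and $K^{(n)}\uparrow K$. It follows that $K$ is positive semidefinite, that $\Lambda=\|T\|_{L^2_\mu\to L^2_\mu}$, and that $\|k_v\|^2\le\Lambda K(v,v)$. In particular, if $\Lambda<\infty$, then all Green balls have finite measure and $[\mu]\le\Lambda$.

\begin{lemma}[Testing on the Green function]\label{lem:sections}
Suppose that $\Gamma$ has no complete minor on $t$ vertices and that $0<\Lambda<\infty$. Then
\[
\Lambda\le C_tR,\qquad R:=\sup_{v\colon\|k_v\|>0}\frac{\langle Tk_v,k_v\rangle}{\|k_v\|^2}.
\]
\end{lemma}

\begin{proof}
Let $0<\delta<1$. Choose a finitely supported $f\ge0$ with $\|f\|=1$ and $\langle Tf,f\rangle\ge(1-\delta)\Lambda$. Then $F=Tf$ satisfies $\|F/\Lambda\|\le1$ and $\|f-F/\Lambda\|^2\le2\delta$.

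Apply Proposition~\ref{prop:meet} to $f$. Take $U$ so large that the two walks meet inside $U$ with probability at least $c_t/2$. Lemma~\ref{lem:cairoli} and Jensen's inequality give
\[
c_t':=(c_t/108)^2\le\E\sum_vw(v)h_v(y)h_v(y')=\sum_vw(v)\int(Ph_v)^2\,d\pi .
\]
Since $\int\phi\,P\phi\,d\pi=\langle T(f\phi),f\phi\rangle/\langle Tf,f\rangle$, the operator $P$ is a positive semidefinite contraction on $L^2_\pi$. Thus $P^2\le P$, and
\[
c_t'(1-\delta)\Lambda\le\sum_vw(v)\|T^{1/2}(fh_v)\|^2 .
\]
Write $fh_v=\Lambda^{-1}Fh_v+(f-F/\Lambda)h_v$. By \eqref{eq:hit}, $Fh_v$ is a multiple of $k_v$. Minkowski's inequality and $\sum_vw(v)h_v^2\le1$ now give
\[
\big(c_t'(1-\delta)\Lambda\big)^{1/2}\le R^{1/2}\|F/\Lambda\|+\Lambda^{1/2}\|f-F/\Lambda\|\le R^{1/2}+(2\delta\Lambda)^{1/2}.
\]
Let $\delta\to0$.
\end{proof}

\begin{lemma}[Testing on level sets]\label{lem:levels}
Let $\Lambda<\infty$ and $0\le k\in L^2_\mu$. Suppose that $\langle T\chi_B,\chi_B\rangle\le\Lambda_0\mu(B)$ for all the sets $B=\{k>s\}$, $s>0$. Then $\langle Tk,k\rangle\le C(\Lambda\Lambda_0)^{1/2}\|k\|^2$ with an absolute constant $C$.
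\end{lemma}

\begin{proof}
We first show that $\|T\|_{L^4_\mu\to L^4_\mu}\le\frac43\Lambda$. We may assume that $X$ is finite. Let $u=Tf$ with $f\ge0$. The Stroock--Varopoulos inequality $(a^2-b^2)^2\le\frac43(a-b)(a^3-b^3)$ gives
\[
\int u^4\,d\mu\le\Lambda\,\En(u^2)\le\tfrac43\Lambda\,\En(u,u^3)=\tfrac43\Lambda\int fu^3\,d\mu ,
\]
and the claim follows from H\"older's inequality.

Put $B_j:=\{k>2^j\}$ and $a_j:=4^j\mu(B_j)$. Then $k\le\sum_j2^j\chi_{B_j}$ and $\sum_ja_j\le\frac43\|k\|^2$. For $i\le j$, let $I_{ij}:=2^{i+j}\langle T\chi_{B_i},\chi_{B_j}\rangle$. The Cauchy--Schwarz inequality for $T$ and the $L^4$ bound give, respectively,
\[
I_{ij}\le\Lambda_0(a_ia_j)^{1/2},\qquad I_{ij}\le\tfrac43\Lambda\,2^{-(j-i)/2}a_i^{1/4}a_j^{3/4}.
\]
Taking the geometric mean, $I_{ij}\le2(\Lambda\Lambda_0)^{1/2}2^{-(j-i)/4}(a_i+a_j)$. Sum over $i$ and $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}(i)}
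Assume $[\mu]<\infty$ and $\mu\ne0$. If we knew that $\Lambda<\infty$, the two lemmas would give $\Lambda\le C_t(\Lambda[\mu])^{1/2}$, which is the assertion. It remains to remove this assumption.

We first check that $k_v\in L^2_\mu$. Let $B=\{k_v>s\}$ and $\phi_n:=\min(K^{(n)}(v,\cdot),s)$. Then $\En(\phi_n)\le\En(\phi_n,K^{(n)}(v,\cdot))=\phi_n(v)\le s$. By the Cauchy--Schwarz inequality for $\En$,
\[
\Big(\int_B\phi_n\,d\mu\Big)^2\le\En(\phi_n)\int_B\int_BK^{(n)}\,d\mu\,d\mu\le s\,[\mu]\,\mu(B).
\]
Letting $n\to\infty$ gives $s\mu(B)\le[\mu]$. Moreover $k_v\le K(v,v)$, because $k_v/K(v,v)$ is a hitting probability for the chain with transitions $c(x,y)/d(x)$. Hence $\|k_v\|^2\le2[\mu]K(v,v)$.

For $\varepsilon>0$, replace $\kappa$ by $\kappa+\varepsilon\mu$, and mark the corresponding objects by $\varepsilon$. Then $K^\varepsilon\le K$ and $\Lambda^\varepsilon\le1/\varepsilon$. As $\varepsilon\downarrow0$ we have $K^\varepsilon\uparrow K$, and so $\Lambda^\varepsilon\uparrow\Lambda$. The resolvent identity holds on each $X_n$, and in the limit it gives
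\[
k_v^\varepsilon=(I-\varepsilon T^\varepsilon)k_v .
\]
The spectrum of $T^\varepsilon$ lies in $[0,1/\varepsilon]$, where $(1-\varepsilon\lambda)^2$ is a decreasing function of $\lambda$. Chebyshev's correlation inequality for the spectral measure of $k_v$ therefore yields the first inequality in
\[
\frac{\langle T^\varepsilon k_v^\varepsilon,k_v^\varepsilon\rangle}{\|k_v^\varepsilon\|^2}\le\frac{\langle T^\varepsilon k_v,k_v\rangle}{\|k_v\|^2}\le C\big(\Lambda^\varepsilon[\mu]\big)^{1/2}.
\]
The second is Lemma~\ref{lem:levels} for $T^\varepsilon$ and the function $k_v$, and it applies because $K^\varepsilon\le K$. By Lemma~\ref{lem:sections}, $\Lambda^\varepsilon\le C_t[\mu]$. Let $\varepsilon\downarrow0$.\qed

\subsection{Proof of Theorem~\ref{thm:B}(ii)}
There are arbitrarily large $3$-regular graphs whose Laplacian $\Delta_N$ has spectral gap at least a fixed $g>0$; see \cite{HLW}. Take such a graph, with $N$ vertices and unit conductances, and let $0<\tau<1$. Add a vertex $o$ adjacent to all the old vertices $x$, and put
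\[
c(x,o)=\kappa(x)=\tau,\qquad\kappa(o)=N/\tau-N\tau/2,\qquad\mu(x)=1,\qquad\mu(o)=N/\tau .
\]
Let $G:=(\Delta_N+2\tau)^{-1}$ and $a:=\tau/N$. Block inversion gives, for old vertices $x,y$,
\[
K(o,o)=a,\qquad K(x,o)=a/2,\qquad K(x,y)=G(x,y)+a/4 .
\]
In particular $\Lambda\ge\|G\|=1/(2\tau)$.

Since $\iint K\,d\mu\,d\mu\le N/(2\tau)+a(2N/\tau)^2\le5\mu(o)$, the quotient in \eqref{eq:KS} is at most $5$ for every set that contains $o$.

Next, let $E_v$ be the set of old vertices $y$ with $K(v,y)\ge K(v,o)$. Then $E_o$ is empty, and $E_x=\{y\colon G(x,y)\ge a/4\}$. The sum of $G(x,y)$ over the $y$ at distance more than $l$ from $x$ is at most $(2\tau)^{-1}(3/(3+2\tau))^l$. Hence
\[
|E_x|\le3^{l+1}+\frac{2N}{\tau^2}\Big(\frac3{3+2\tau}\Big)^l\le\tau N,
\]
if we choose first $l$ and then $N$ large. For $B\subseteq E_x$ the spectral gap shows that the quotient in \eqref{eq:KS} is at most
\[
\frac1g+\frac{|B|}{2\tau N}+\frac{a|B|}4\le\frac1g+1 .
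\]
A Green ball with centre $v$ either contains $o$ or is contained in $E_v$. So $[\mu]\le5+1/g$, while $\Lambda\ge1/(2\tau)$.

Let $\Gamma_0$ be this graph. If it is a minor of $\Gamma$, apply Lemma~\ref{lem:contract} and put the mass of $u$ on one point of $A_u$. For large $R$, a Green ball of $K_R$ either contains the point that carries $\mu(o)$, or carries only masses from one set $E_v$. The quotients of the finitely many subsets of $\supp\mu$ converge as $R\to\infty$, and so does $\Lambda$. Taking $\tau$ small completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:torus}}
On the toroidal grid of mesh $1/N$, let the conductances be the values of $a$ at the midpoints of the edges, and take $N^{-2}\kappa$ and $N^{-2}m$ as the potential and the measure. This graph embeds in the torus, so it has no complete minor on $8$ vertices. Identify grid functions with step functions. Then the Green function $K_N$ is the integral kernel of $L_N^{-1}$, where $L_N$ is the five-point approximation of $L=-\operatorname{div}(a\nabla)+\kappa$.

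The energy identity bounds $u$ and its first difference quotients in $L^2$ by $C\|L_Nu\|_{L^2}$. The equation then bounds the discrete Laplacian of $u$ in the same way. Here $C$ depends on $a$ and $\kappa$ but not on $N$. By discrete Fourier series, the functions $L_N^{-1}f_N$ are uniformly bounded and uniformly H\"older continuous on the grids whenever $f_N$ is bounded in $L^2$. Pairing with smooth functions identifies their limits. So, if $f_N\to f$ weakly in $L^2$, then $L_N^{-1}f_N\to L^{-1}f$ uniformly.

If $v_N\to v$, this means that the pairing of $K_N(v_N,\cdot)$ with any weakly convergent sequence of step functions converges to the expected limit. Hence $K_N(v_N,\cdot)\to K(v,\cdot)$ in $L^2$, and the quotients in Lemma~\ref{lem:sections} converge. Testing with smooth functions gives $\Lambda\le\liminf_N\Lambda_N$. By compactness of the torus, the conclusion of Lemma~\ref{lem:sections} therefore holds for $K$ with the absolute constant $C_8$.

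The proof of Lemma~\ref{lem:levels} applies without change, since $|\nabla u^2|^2=\frac43\nabla u\cdot\nabla u^3$. Thus $\Lambda\le C(\Lambda[\mu])^{1/2}$. As $\Lambda<\infty$, this gives $\Lambda\le C[\mu]$. The inequality $[\mu]\le\Lambda$ is immediate.\qed

\end{document}
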